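\documentclass[a4paper,11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Picard theorems on minimal submanifolds and branched covers}
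\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Rickman's Picard theorem to minimal submanifolds of finite density and to finite branched covers of $\R^n$, where the Poincar\'e inequality may fail. On a minimal surface of density $\Theta$ and arbitrary topology, we prove a Picard theorem and a defect relation with the optimal constant $2\lfloor\Theta\rfloor$.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ and $M'$ be connected, oriented Riemannian manifolds of dimension $n\ge2$, and let $K\ge1$. A continuous map $f\in W^{1,n}_\loc(M,M')$ is \emph{$K$-quasiregular} if
\[
	|Df|^n\le KJ_f
\]
almost everywhere (a.e.), where $|Df|$ is the operator norm of the derivative and $J_f$ is its determinant. For $n=2$ and $K=1$ these are the holomorphic maps. Rickman \cite{Ri1} discovered that Picard's theorem persists in this generality.

\begin{thm}[Rickman]
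	A non-constant $K$-quasiregular map $\R^n\to\Sph^n$ omits at most $q(n,K)<\infty$ points.
\end{thm}

A basic problem is to decide which manifolds can replace $\R^n$ as the domain. The existing answers rest on a scale-invariant Harnack inequality. They therefore leave out a class of manifolds whose function theory is otherwise close to Euclidean, namely the minimal submanifolds of Euclidean volume growth. In this article we solve the problem for that class.

Let $X\colon M\to\R^N$ be a proper minimal immersion, and let $\alpha_n$ be the volume of the unit ball of $\R^n$. By the monotonicity formula, the \emph{density at infinity}
\[
	\Theta=\lim_{r\to\infty}\frac{\vol\{|X|<r\}}{\alpha_nr^n}\in[1,\infty]
\]
exists.

\begin{thm}\label{thm:minimal}
	Let $X\colon M\to\R^N$ be a proper minimal immersion of a connected, oriented $n$-manifold, with $\Theta<\infty$. Then a non-constant $K$-quasiregular map $M\to\Sph^n$ omits at most $C(n)K^{n-1}\Theta$ points.
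\end{thm}

Nothing is assumed about the codimension, curvature, topology or stability of $M$. To our knowledge, it was not known that the omitted set is finite, even for meromorphic functions on surfaces in $\R^3$. For meromorphic functions we determine the exact bound in Theorem \ref{thm:sharp}.

\subsection{Background on Picard theorems on manifolds}

Eremenko and Lewis \cite{EL,Le} derived Rickman's theorem from the Harnack inequality for quasilinear equations of $n$-Laplace type. Holopainen and Rickman \cite{HR} carried this method over to manifolds of non-negative Ricci curvature. It applies more generally under volume doubling and a Poincar\'e inequality; see Coulhon, Holopainen and Saloff-Coste \cite{CHS}.

A minimal submanifold may consist of large sheets joined by very thin necks, and then no uniform Poincar\'e inequality holds. It does satisfy the Sobolev inequality of Michael and Simon \cite{MS}. In the linear theory this suffices for strong finiteness theorems: Colding and Minicozzi \cite{CM1} and Li \cite{Li} showed that, when $\Theta<\infty$, the harmonic functions of a given polynomial growth form a finite-dimensional space. See also the recent Liouville theorem for minimal disks in \cite{CM2}.

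A second line of results concerns Riemann surfaces with a proper holomorphic map of degree $\ell$ onto $\C$. R\'emoundos \cite{Re} proved that a non-constant meromorphic function on such a surface omits at most $2\ell$ values, and Selberg and Valiron \cite{Se,Va} proved the corresponding defect relation. These proofs use the algebraic equation satisfied by the $\ell$ branches of the function. There is no such equation for a quasiregular map in space, or for a function on a minimal surface.

On more general domains, the second main theorem contains an Euler characteristic or Ricci curvature term; see \cite{SN,At}, and \cite{Do} for K\"ahler manifolds of non-negative Ricci curvature. On a minimal surface of infinite genus this term need not be negligible.

\subsection{Other versions of Theorem \ref{thm:minimal}}

The proof uses only the Sobolev inequality and the volume bound, so the result has an intrinsic form.

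\begin{thm}\label{thm:sobolev}
	Let $M$ be a complete, connected, oriented Riemannian $n$-manifold. Suppose that every ball of radius $r$ has volume at most $\Theta\alpha_nr^n$, and that $\|\varphi\|_{L^{n/(n-1)}}\le S\|\nabla\varphi\|_{L^1}$ for all $\varphi\in C_0^\infty(M)$. Then a non-constant $K$-quasiregular map $M\to\Sph^n$ omits at most $C(n,S)K^{n-1}\Theta$ points.
\end{thm}

We also obtain the theorem of R\'emoundos in all dimensions.

\begin{thm}\label{thm:covers}
	Suppose that $M$ admits a proper $K_0$-quasiregular map of degree $\ell$ onto $\R^n$. Then a non-constant $K$-quasiregular map $M\to\Sph^n$ omits at most $C(n,K_0)K^{n-1}\ell$ points.
\end{thm}

The linear dependence on $\ell$ is optimal by Example \ref{ex:linear}. For $n\ge3$ the bounds must depend on $K$, already when $M=\R^n$; see \cite{DP}.

\subsection{The two-dimensional case}

By a \emph{proper minimal surface} we mean a connected Riemann surface $M$ with a proper, non-constant, conformal harmonic map $X\colon M\to\R^N$. Branch points are allowed, and area is counted with multiplicity. In particular, an $\ell$-sheeted cover of $\C$ is a proper minimal surface of density $\ell$.

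\begin{thm}\label{thm:sharp}
	A non-constant meromorphic function on a proper minimal surface of density $\Theta<\infty$ omits at most $2\lfloor\Theta\rfloor$ values.
\end{thm}

This contains the theorems of Picard and R\'emoundos. For each integer $\Theta\ge2$, equality occurs on an embedded surface in $\R^3$ with one end; see Example \ref{ex:towers}.

Theorem \ref{thm:sharp} is a consequence of a defect relation, which we state for holomorphic curves $f\colon M\to\CP^h$. Let $A(r)$ be the integral over $\{|X|<r\}$ of the pull-back of the Fubini--Study form, normalized so that a line has area one. Given a hypersurface $D\not\supset f(M)$, let $n(r,D)$ be the number of points of $f^*D$ in $\{|X|<r\}$, counted with multiplicity and divided by $\deg D$. Put
\[
	T(r)=\int_1^rA(t)\,\frac{dt}t,\qquad N(r,D)=\int_1^rn(t,D)\,\frac{dt}t .
\]

\begin{restatable}{thm}{defectthm}\label{thm:defect}
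	Let $M$ be a proper minimal surface of density $\Theta<\infty$, and let $f\colon M\to\CP^h$ be holomorphic and non-constant. There is a set $E\subset[1,\infty)$ of finite logarithmic measure with the following property. If $D_1,\dots,D_q$ are hypersurfaces not containing $f(M)$, and each point of $\overline{f(M)}$ lies on at most $\kappa$ of them, then
	\[
		\limsup_{r\to\infty,\ r\notin E}\ \sum_{k=1}^q\Bigl(1-\frac{n(r,D_k)}{A(r)}\Bigr)^+\le2\kappa\lfloor\Theta\rfloor .
	\]
	The same holds with $N(r,D_k)/T(r)$ in place of $n(r,D_k)/A(r)$.
\end{restatable}

For $h=\kappa=1$, it follows that the Nevanlinna defects of a meromorphic function have sum at most $2\lfloor\Theta\rfloor$. An omitted value has defect one, so this gives Theorem \ref{thm:sharp}. For $M=\C$, the defect bound $2\kappa$ is due to Eremenko and Sodin \cite{ES}. As another consequence, the generalized Gauss map of a non-flat $M$ omits at most $2(N-1)\lfloor\Theta\rfloor$ hypersurfaces of $\CP^{N-1}$ in general position, whatever their degrees.

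\subsection{Main ideas of the proofs}

Small neighborhoods of $q$ omitted points have disjoint pre-images, called tracts. In any ball, one of the tracts has normalized volume $O(\Theta/q)$. Following Bonk and Poggi-Corradini \cite{BPC}, we compare an upper bound for the energy of a logarithmic potential with a lower bound for a capacity. We obtain the upper bound by integrating a pulled-back $(n-1)$-form by parts, as Kangasniemi and Onninen do in \cite[Section 4]{KO}. The new point is that all leading terms can be confined to the thin tract. On a set of small volume the Sobolev inequality does the work of the Poincar\'e inequality, and its constant does not involve $\Theta$.

The sharp constant needs a different argument. As in \cite{ES}, we pass to limits of normalized potentials, but now the surface degenerates as well, and a potential may tend to infinity on some sheets while staying bounded on others. We show that the region where it tends to infinity is itself a stationary integral varifold. A dimension reduction then leaves only a cone, a union of half-planes, or a plane, and there the deficient targets can be counted against the sheets. The count in the plane uses an argument of Eremenko \cite{Er}. Tangent measures were combined with unique continuation in a similar way by Tolsa and Volberg \cite{TV}.

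\subsection{The structure of this paper}

Section \ref{sect:prelim} introduces a setting that covers Theorems \ref{thm:minimal}--\ref{thm:covers} and collects consequences of the Sobolev inequality. Section \ref{sect:energy} contains the energy estimates, and the three theorems are proved in Section \ref{sect:main}. Section \ref{sect:surfaces} is devoted to Theorem \ref{thm:defect}, and Section \ref{sect:examples} to examples.

\section{Preliminaries on the Sobolev inequality}\label{sect:prelim}

We write $a\lesssim_{n,S}b$ if $a\le C(n,S)b$, and likewise for other parameters. Euclidean balls are denoted by $\B(z,r)$. Integrals over $M$ with no indicated measure are taken with respect to Riemannian volume.

A non-constant quasiregular map is open and discrete, has positive Jacobian a.e., and obeys the change of variables formula; see \cite{Ri2}. If $g\in W^{1,n}_\loc(M,\R^n)$ is continuous and $\beta$ is a smooth $(n-1)$-form on $\R^n$, then smooth approximation gives
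\begin{equation}\label{eq:stokes}
	\int_M\psi\,g^*d\beta=-\int_Md\psi\wedge g^*\beta
\end{equation}
for every continuous, compactly supported $\psi\in W^{1,n}(M)$.

\subsection{Admissible manifolds}

\begin{defn}
	A connected, oriented, non-compact Riemannian $n$-manifold $M$ is \emph{$(S,\Theta)$-admissible} if it carries a continuous pseudometric $\sd$ and an a.e.\ positive function $\rho\in L^n_\loc(M)$ with the properties below. Here $\sd_x=\sd(x,\cdot)$, $B(x,r)=\{\sd_x<r\}$, and $m=\rho^n\vol$.
	\begin{enumerate}[label=(A\arabic*)]
		\item\label{A1} Each $\sd_x$ is proper, has finitely many zeros, and lies in $W^{1,n}_\loc(M)$ with $|\nabla\sd_x|\le\rho$.
		\item\label{A2} For all $\varphi\in C^\infty_0(M)$,
		\[
			\Bigl(\int|\varphi|^{\frac n{n-1}}\,dm\Bigr)^{\frac{n-1}n}\le S\int|\nabla\varphi|\,\rho^{n-1}.
		\]
		\item\label{A3} $m(B(x,r))\le\Theta\alpha_nr^n$ for all $x\in M$ and $r>0$.
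	\end{enumerate}
\end{defn}

By approximation, \ref{A2} extends to continuous, compactly supported $\varphi\in W^{1,n}(M)$. If $B=B(x,r)$, we write $cB=B(x,cr)$.

\begin{lemma}\label{lem:admissible}
	The manifolds of Theorem \ref{thm:sobolev} are $(S,\Theta)$-admissible. Those of Theorems \ref{thm:minimal} and \ref{thm:defect} are $(C(n),\Theta)$-admissible. Those of Theorem \ref{thm:covers} are $(C(n,K_0),K_0\ell)$-admissible.
\end{lemma}

\begin{proof}
	In the first case, take the Riemannian distance and $\rho=1$. In the second, take $\sd(x,y)=|X(x)-X(y)|$ and $\rho=|DX|$, using any conformal metric if $M$ is a Riemann surface. Then \ref{A3} follows from the monotonicity formula and \ref{A2} is the Michael--Simon inequality \cite{MS}. Branch points are isolated, and can be cut out at an arbitrarily small cost in \ref{A2}.

	In the third case, let $\pi\colon M\to\R^n$ be the covering map, and take $\sd(x,y)=|\pi(x)-\pi(y)|$ and $\rho=|D\pi|$. Property \ref{A1} is clear, and $\rho^n\le K_0J_\pi$ gives \ref{A3}. For \ref{A2}, put $\Phi(y)=\sum_{\pi(x)=y}|\varphi(x)|$. By \eqref{eq:stokes},
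	\[
		\Bigl|\int_{\R^n}\Phi\,d\beta\Bigr|=\Bigl|\int_M|\varphi|\,\pi^*d\beta\Bigr|\le\|\beta\|_{L^\infty}\int|\nabla\varphi|\,\rho^{n-1}
	\]
	for every test form $\beta$. So the total variation of $\Phi$ is at most $\int|\nabla\varphi|\rho^{n-1}$. Since $\int|\varphi|^{n/(n-1)}dm\le K_0\int_{\R^n}\Phi^{n/(n-1)}$, the Euclidean Sobolev inequality for functions of bounded variation gives \ref{A2}.
\end{proof}

For the rest of this section, $M$ is $(S,\Theta)$-admissible.

\begin{lemma}\label{lem:lower}
	Every ball satisfies $m(B(x,r))\ge(r/nS)^n$. If $U$ is a neighborhood of $x$, then $m(U\cap B(x,r))\ge(r/nS)^n$ for all small $r$.
\end{lemma}

\begin{proof}
	Let $W\ni x$ be open with $\partial W\cap B(x,r)=\emptyset$, and put $Y(s)=m(W\cap B(x,s))>0$. For $s+\eps<r$, apply \ref{A2} to the function which is $\min\{1,(s+\eps-\sd_x)^+/\eps\}$ in $W$ and zero elsewhere. Letting $\eps\to0$, we get $Y^{(n-1)/n}\le SY'$ a.e.\ in $(0,r)$. Hence $Y(r)\ge(r/nS)^n$. The first claim is the case $W=M$. For the second, use \ref{A1} to choose a relatively compact $W\subset U$ with $\sd_x>0$ on $\partial W$.
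\end{proof}

Next is a version of Rickman's hunting lemma; compare \cite[Lemma 2.1]{BPC}. We need its constant to be independent of $\Theta$.

\begin{lemma}\label{lem:hunting}
	Let $\mu$ be a Radon measure on $M$ without atoms, with $\mu(M)=\infty$. Then there are balls $B_j$ such that $\mu(B_j)\to\infty$ and $\mu(4B_j)\le4^{n+1}\mu(B_j)$.
\end{lemma}

\begin{proof}
	Otherwise there is $a>0$ such that $\mu(4B)>4^{n+1}\mu(B)$ whenever $\mu(B)\ge a$. Let $B$ be a ball of radius $r$ with $\mu(B)\ge a$. Then $\mu(4^iB)\ge4^{i(n+1)}a$ for all $i\ge1$. By \ref{A3} and Lemma \ref{lem:lower}, a maximal $r/2$-separated subset of $4^iB$ has at most $C4^{in}$ points, where $C=C(n,S,\Theta)$. Fix $i$ with $4^i\ge C$. Then some ball of radius $r/2$ centered in $4^iB$ has measure at least $a$.

	Iterating, we find balls of measure at least $a$ whose radii tend to zero and whose centers stay in a compact set. If $x$ is a limit point of the centers, then the finite set $\{\sd_x=0\}$ has measure at least $a$. This is impossible.
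\end{proof}

\subsection{Functions with small support}

The next two lemmas are proved by De Giorgi's iteration, whose basic step is as follows. Let $v\colon M\to(-\infty,\infty]$ be continuous, with truncations in $W^{1,n}_\loc(M)$. For $r'<r$ and $t<t'$, set
\[
	Y=m(B(x,r)\cap\{v>t\}),\qquad Y'=m(B(x,r')\cap\{v>t'\}),
\]
and let $e$ be the integral of $|\nabla v|^n$ over $B(x,r)\cap\{t<v<t'\}$. Apply \ref{A2} to the product of $\min\{1,(r-\sd_x)^+/(r-r')\}$ and $\min\{1,(v-t)^+/(t'-t)\}$. By H\"older's inequality,
\begin{equation}\label{eq:step}
	(Y')^{\frac{n-1}n}\le S\Bigl(\frac{e^{1/n}}{t'-t}+\frac{Y^{1/n}}{r-r'}\Bigr)Y^{\frac{n-1}n}.
\end{equation}

The first lemma is our capacity estimate. The covering argument at its end is familiar from the work of Heinonen and Koskela \cite{HK}.

\begin{lemma}\label{lem:capacity}
	There is $\tau_0=\tau_0(n,S)>0$ with the following property. Let $B=B(p,r)$, $0<\tau\le\tau_0$, and $L>0$. Let $v\in W^{1,n}_\loc(M)$ be continuous and non-negative, with $m(3B\cap\{v>0\})\le\tau r^n$. If $\max_{\{\sd_p=s\}}v\ge L$ for every $s\in(2r,3r)$, then
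	\[
		L^n\lesssim_{n,S}\tau^{\frac1{n-1}}\int_{3B\cap\{0<v<L\}}|\nabla v|^n.
	\]
\end{lemma}

\begin{proof}
	We may replace $v$ by $\min\{v,L\}$. Put $\eps=(4^nS)^{-n}$ and $r_0=(8\tau/\eps)^{1/(n-1)}r$, and choose $\tau_0$ so that $r_0\le r/2$. By Fubini's theorem,
	\[
		\int_{2r}^{5r/2}m\bigl(\{|\sd_p-s|<r_0\}\cap\{v>0\}\bigr)\,ds\le2r_0\tau r^n.
	\]
	Hence the integrand is at most $8r_0\tau r^{n-1}=\eps r_0^n$ on a set $J\subset(2r,5r/2)$ of length at least $r/4$.

	Fix $s\in J$, and choose $x_s$ with $\sd_p(x_s)=s$ and $v(x_s)=L$. Let $r_i=2^{-i}r_0$ and $t_i=(1-2^{-i/n})L/2$. We claim that
	\begin{equation}\label{eq:good_ball}
		\int_{B(x_s,r_i)}|\nabla v|^n>\eps(t_{i+1}-t_i)^n\qquad\text{for some }i\ge0.
	\end{equation}
	Suppose not, and let $Y_i=m(B(x_s,r_i)\cap\{v>t_i\})$. Then $Y_0\le\eps r_0^n$. Whenever $Y_i\le\eps r_i^n$, the coefficient of $Y_i^{(n-1)/n}$ in \eqref{eq:step} is at most $3S\eps^{1/n}\le4^{1-n}$, and so $Y_{i+1}\le4^{-n}Y_i$. By induction, $Y_i/r_i^n\to0$. Since $\{v>L/2\}$ is a neighborhood of $x_s$, this contradicts Lemma \ref{lem:lower}.

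	By \eqref{eq:good_ball}, each $s\in J$ has a radius $\varrho_s\le r_0$ with
	\[
		\int_{B(x_s,\varrho_s)}|\nabla v|^n\gtrsim_{n,S}L^n\varrho_s/r_0.
	\]
	The $5r$-covering lemma gives a disjoint family of intervals $(s-\varrho_s,s+\varrho_s)$ with $\sum\varrho_s\ge r/40$. The corresponding balls are disjoint and lie in $3B$. Summing, we get $\int_{3B}|\nabla v|^n\gtrsim_{n,S}L^nr/r_0$, as claimed.
\end{proof}

The second lemma is an inequality of Trudinger type, used only in Section \ref{sect:surfaces}.

\begin{lemma}\label{lem:exp}
	Let $n=2$ and $\eps_0=(16S)^{-2}$. Let $B=B(x,r)$, and let $v$ be as in \eqref{eq:step}. If $\int_{2B}|\nabla v|^2\le\Lambda$ and $m(2B\cap\{v>0\})\le\eps_0r^2$, then
	\[
		\int_{B\cap\{v>0\}}\exp(2v)\,dm\lesssim_{S,\Lambda}r^2.
	\]
\end{lemma}

\begin{proof}
	Let $t_0=0$. By the intermediate value theorem, we can successively choose $t_{i+1}>t_i$ such that
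	\[
		(t_{i+1}-t_i)^2=1+64S^2e_i,\qquad e_i=\int_{2B\cap\{t_i<v<t_{i+1}\}}|\nabla v|^2.
	\]
	Since $\sum e_i\le\Lambda$, we have $i\le t_i\le i+8S\sqrt{i\Lambda}$. For $Y_i=m((1+2^{-i})B\cap\{v>t_i\})$, inequality \eqref{eq:step} gives
	\[
		\sqrt{Y_{i+1}}\le\bigl(\tfrac18+2^{i+1}S\sqrt{Y_i}/r\bigr)\sqrt{Y_i}.
	\]
	By induction, $Y_i\le16^{-i}\eps_0r^2$. The integral is at most $\sum_i\exp(2t_{i+1})Y_i$, and the claim follows from $\exp(2)<16$.
\end{proof}

On a proper minimal surface, the same proof applies to $B=X^{-1}\B(z,r)$ for any $z\in\R^N$, with $|X-z|$ in place of $\sd_x$.

\section{Energy estimates in a tract}\label{sect:energy}

Let $\omega=(1+|y|^2)^{-n}dy_1\wedge\dots\wedge dy_n$. Under stereographic projection, this is a constant multiple of the volume form of $\Sph^n$. It has the smooth primitive
\[
	\beta=b(|y|)\sum_{i=1}^n(-1)^{i-1}y_i\,dy_1\wedge\dots\wedge\widehat{dy_i}\wedge\dots\wedge dy_n,\qquad b(t)=\int_0^1\frac{s^{n-1}\,ds}{(1+s^2t^2)^n}.
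\]
For $t\ge1$, the quantity $t^nb(t)$ lies between two positive constants depending only on $n$. Moreover, $|\beta|=|y|b(|y|)$ and $d\log|y|\wedge\beta=b(|y|)\,dy_1\wedge\dots\wedge dy_n$.

Let $M$ be $(S,\Theta)$-admissible, and let $g\colon M\to\R^n$ be non-constant and $K$-quasiregular. Fix $R\ge1$ and set
\[
	\mu=g^*\omega,\qquad u=\log^+(|g|/R),\qquad W=\{u>0\}.
\]
We regard $\mu$ as a measure. Writing $G=|Dg|/|g|$, we have a.e.\ in the tract $W$
\begin{equation}\label{eq:inside}
	|\nabla u|\le G,\qquad|g^*\beta|\lesssim_nG^{n-1},\qquad G^n\vol\lesssim_nK\,du\wedge g^*\beta.
\end{equation}
In $M\setminus W$ we have $|g|\le R$, and therefore
\begin{equation}\label{eq:outside}
	|g^*\beta|^{\frac n{n-1}}\vol\lesssim_{n,K,R}\mu.
\end{equation}

We first record the standard Liouville theorem.

\begin{lemma}\label{lem:liouville}
	The map $g$ is unbounded.
\end{lemma}

\begin{proof}
	Otherwise we can choose $R$ with $W=\emptyset$. For a cutoff function $\eta\ge0$, use \eqref{eq:stokes} with $\psi=\eta^n$. By \eqref{eq:outside} and H\"older's inequality, $\int\eta^nd\mu\lesssim_{n,K,R}\int|\nabla\eta|^n$. Take $\eta=\min\{1,\log^+(r^2/\sd_p)/\log r\}$. By \ref{A3}, the right side is $O((\log r)^{1-n})$ as $r\to\infty$. Thus $\mu=0$, and $g$ is constant.
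\end{proof}

The following estimates are analogues of \cite[Lemmas 4.2 and 5.4]{BPC}, with the volume of the tract kept as a factor.

\begin{lemma}\label{lem:energy}
	Let $B=B(p,r)$, and suppose that $m(W\cap4B)\le\tau r^n$. Put
	\[
		L=\max_{\{\sd_p\le2r\}}u,\qquad I=\int_{3B\cap\{0<u<L\}}G^n.
	\]
	Then there is $C_0=C_0(n,K,R,\Theta)$ such that
	\begin{align}
		I&\lesssim_nKL\bigl(\mu(4B)+C_0\bigr)+K^nL^n\tau,\label{eq:upper}\\
		\mu(B)&\lesssim_n\tau^{\frac1n}I^{\frac{n-1}n}+C_0.\label{eq:flux}
	\end{align}
\end{lemma}

\begin{proof}
	Let $\eta=\min\{1,(4-\sd_p/r)^+\}$. Then $\int_W|\nabla\eta|^n\le\tau$ and $\int_M|\nabla\eta|^n\lesssim_n\Theta$. With $\psi=\eta^n(L-u)^+$, identity \eqref{eq:stokes} reads
	\[
		\int_{\{0<u<L\}}\eta^n\,du\wedge g^*\beta=\int\psi\,d\mu+\int(L-u)^+\,d(\eta^n)\wedge g^*\beta.
	\]
	Split the last integral into its parts over $W$ and $M\setminus W$. Put $\tilde I=\int_{\{0<u<L\}}\eta^nG^n$, so that $I\le\tilde I<\infty$. By \eqref{eq:inside}, \eqref{eq:outside} and H\"older's inequality,
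	\[
		K^{-1}\tilde I\lesssim_nL\mu(4B)+L\tau^{\frac1n}\tilde I^{\frac{n-1}n}+C(n,K,R,\Theta)L\mu(4B)^{\frac{n-1}n}.
	\]
	Young's inequality now gives \eqref{eq:upper}.

	For \eqref{eq:flux}, take $\eta=\min\{1,(2-\sd_p/r)^+\}$ and $\psi=\eta^n$. Since $g$ is open, $u<L$ in $W\cap2B$. The same splitting gives
	\[
		\int\eta^nd\mu\lesssim_n\tau^{\frac1n}I^{\frac{n-1}n}+C(n,K,R,\Theta)\Bigl(\int\eta^nd\mu\Bigr)^{\frac{n-1}n},
	\]
	and we conclude by Young's inequality again.
\end{proof}

\section{The proof of Theorems \ref{thm:minimal}, \ref{thm:sobolev} and \ref{thm:covers}}\label{sect:main}

By Lemma \ref{lem:admissible}, all three theorems are cases of the following one.

\begin{thm}\label{thm:general}
	If $M$ is $(S,\Theta)$-admissible, then a non-constant $K$-quasiregular map $f\colon M\to\Sph^n$ omits at most $C(n,S)K^{n-1}\Theta$ points.
\end{thm}

\begin{proof}
	Suppose that $f$ omits distinct points $a_1,\dots,a_q$. Composing $f$ with a rotation that takes $a_k$ to $\infty$, we obtain a $K$-quasiregular map $g_k\colon M\to\R^n$. The measure $\mu=g_k^*\omega$ does not depend on $k$. Choose $R\ge1$ so large that the tracts $W_k=\{|g_k|>R\}$ are disjoint, and put
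	\[
		\tau=4^n\alpha_n\Theta/q,\qquad\gamma=\tau^{\frac1{n-1}}.
	\]
	We must show that $K\gamma\gtrsim_{n,S}1$. Assume instead that $K\gamma\le c$, where $c=c(n,S)>0$ is small enough for the steps below. In particular, $\tau\le\tau_0$.

	Let $B=B(p,r)$ be any ball. By \ref{A3}, there is an index $k$ with $m(W_k\cap4B)\le\tau r^n$. Define $u$, $L$ and $I$ as in Section \ref{sect:energy} for $g=g_k$. The function $|g_k|$ has no local maximum. Hence, if $L>0$, then $\max_{\{\sd_p=s\}}u\ge L$ for all $s>2r$. Lemma \ref{lem:capacity} gives
	\begin{equation}\label{eq:cap}
		L^n\lesssim_{n,S}\gamma I,
	\end{equation}
	which is trivial if $L=0$.

	By \eqref{eq:cap}, the last term of \eqref{eq:upper} is at most $C(n,S)(K\gamma)^nI$. For small $c$ it can be absorbed, leaving $I\lesssim_nKL(\mu(4B)+C_0)$. Combining this with \eqref{eq:cap}, we get
	\begin{equation}\label{eq:L}
		L^{n-1}\lesssim_{n,S}K\gamma\bigl(\mu(4B)+C_0\bigr)
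	\end{equation}
	and $I^{(n-1)/n}\lesssim_{n,S}K\gamma^{1/n}(\mu(4B)+C_0)$. Since $\tau\gamma=\gamma^n$, inequality \eqref{eq:flux} becomes
	\begin{equation}\label{eq:growth}
		\mu(B)\lesssim_{n,S}K\gamma\bigl(\mu(4B)+C_0\bigr)+C_0.
	\end{equation}

	If $\mu(M)<\infty$, then \eqref{eq:L} bounds $\min_k\max_{\{\sd_p\le2r\}}|g_k|$ independently of $r$. This contradicts Lemma \ref{lem:liouville}. If $\mu(M)=\infty$, apply \eqref{eq:growth} to the balls of Lemma \ref{lem:hunting}, divide by $\mu(B_j)$, and let $j\to\infty$. We obtain $1\lesssim_{n,S}K\gamma\le c$, which is false for small $c$.
\end{proof}

\section{The two-dimensional case}\label{sect:surfaces}

Throughout this section, $X$, $f$ and $D_1,\dots,D_q$ are as in Theorem \ref{thm:defect}, $m$ is the area measure of $X$, and $Q=2\kappa\lfloor\Theta\rfloor$.

Let $\mu$ be the pull-back of the Fubini--Study form, and let $\nu_k$ be the divisor $f^*D_k$ divided by $\deg D_k$. We regard both as measures on $M$. Let $P_k$ be a homogeneous polynomial defining $D_k$, with $|P_k|\le1$ on the unit sphere. Using local lifts $\tilde f$ of $f$ to $\C^{h+1}\setminus\{0\}$, define
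\[
	u_k=\frac1{2\pi\deg D_k}\log\frac{|\tilde f|^{\deg D_k}}{|P_k(\tilde f)|}.
\]
Then
\begin{equation}\label{eq:PL}
	u_k\ge0,\qquad\Delta u_k=\mu-\nu_k.
\end{equation}
By compactness of $\overline{f(M)}$, there is $t_*>0$ such that
\begin{equation}\label{eq:position}
	\#\{k:u_k(x)>t_*\}\le\kappa\qquad\text{for all }x\in M.
\end{equation}

\subsection{Rescaled limits}

All varifolds below are two-dimensional, and $\|V\|$ denotes the weight measure of $V$. We use the following facts; see \cite{Al,Si} for the first three.
\begin{enumerate}[label=(V\arabic*)]
	\item\label{V1} (Allard's compactness theorem) Integral varifolds in an open set with locally uniformly bounded mass and first variation have a subsequence converging to an integral varifold.
	\item\label{V2} A stationary integral varifold has density at least one at every point of its support. If it is supported in a connected, smooth, properly embedded surface, then it is a constant multiple of that surface.
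	\item\label{V3} The blow-ups of a stationary integral varifold at a point subconverge to stationary integral cones. A tangent cone to such a cone at a point other than the vertex is a finite sum of half-planes with a common boundary line.
	\item\label{V4} (White \cite[Theorem 3.3]{Wh}) If stationary integral varifolds have zero boundary as flat chains mod $2$, then so does their limit. If the limit is a sum of half-planes with a common boundary line, then their number, counted with multiplicity, is therefore even.
\end{enumerate}

Given $z_j\in\R^N$ and $r_j,L_j>0$, put $X_j=(X-z_j)/r_j$ and
\[
	m_j=r_j^{-2}m,\qquad\mu_j=L_j^{-1}(X_j)_*\mu,\qquad\nu_{jk}=L_j^{-1}(X_j)_*\nu_k.
\]
Let $V_j$ be the stationary integral varifold defined by $X_j$. It has zero boundary mod $2$, because $X_j$ is proper and $M$ has no boundary. Suppose that $V_j\to V$ in $\R^N$, and that $\mu_j\to\bar\mu$ and $\nu_{jk}\to\bar\nu_k$ as Radon measures in $\B(0,1)$. If also $L_j\to\infty$, we call $(V,\bar\mu,(\bar\nu_k))$ a \emph{rescaled limit}. The monotonicity formula gives
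\[
	\|V\|(\B(z,r))\le\pi\Theta r^2,\qquad\spt\bar\mu\subset\spt\|V\|.
\]

Our goal is the following local form of the defect relation.

\begin{prop}\label{prop:local}
	For every rescaled limit, at $\bar\mu$-a.e.\ point at most $Q$ of the derivatives $d\bar\nu_k/d\bar\mu$ are less than one. In particular, $\sum_k\bar\nu_k\ge(q-Q)\bar\mu$.
\end{prop}

We first describe the limiting behavior of $u_k/L_j$ in $\Omega=\B(0,3/4)$. The measures $\sigma_k$ and $\sigma_k^\infty$ below record the area on which the limit is positive and infinite, respectively.

\begin{lemma}\label{lem:structure}
	Assume the convergences above, with either $L_j\to\infty$ or $L_j\equiv1$. Then there are measures $\sigma_k^\infty\le\sigma_k\le\|V\|$ on $\Omega$ with the following properties.
	\begin{enumerate}[label=(\roman*)]
		\item\label{S1} Each $\sigma_k^\infty$ is the weight of a stationary integral varifold in $\Omega$, and $\sum_k\sigma_k^\infty\le\kappa\|V\|$.
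		\item\label{S2} We have $\sigma_k=\theta_k\cH^2$, where $\theta_k\ge1$ a.e.\ on $\{\theta_k>0\}$. If $L_j\to\infty$, then $\sum_k\sigma_k\le\kappa\|V\|$.
		\item\label{S3} On $\Omega_k=\Omega\setminus\spt\sigma_k^\infty$ there is a locally $\|V\|$-integrable function $U_k\ge0$, vanishing a.e.\ on $\{\theta_k=0\}$, such that
		\[
			\int U_k(z)\tr_{T_zV}D^2\phi(z)\,d\|V\|(z)=\int\phi\,d(\bar\mu-\bar\nu_k)
		\]
		for all $\phi\in C_0^\infty(\Omega_k)$.
	\end{enumerate}
\end{lemma}

\begin{proof}
	Put $w_{jk}=u_k/L_j$. After passing to a subsequence, the measures $(X_j,w_{jk})_*m_j$ converge on $\Omega\times[0,\infty]$ to a measure $\lambda_k$ with first marginal $\|V\|$. For Borel sets $F\subset\Omega$ and $0\le t<\infty$, define
	\[
		\sigma_k^t(F)=\lambda_k(F\times(t,\infty]),\qquad\sigma_k=\sigma_k^0,\qquad\sigma_k^\infty(F)=\lambda_k(F\times\{\infty\}).
	\]
	By \eqref{eq:position} and lower semicontinuity, $\sum_k\sigma_k^t\le\kappa\|V\|$ whenever $tL_j\ge t_*$ for all large $j$. This proves both inequalities for the sums. We now fix $k$ and drop it from the notation.

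	\emph{Step 1: a logarithmic energy bound.} Let $v_j=\log(1+w_j)$. Let $\eta=\zeta\circ X_j$, where $\zeta\in C_0^\infty(\B(0,1))$ is non-negative and equals one on $\Omega$. Test \eqref{eq:PL} with
	\[
		\eta^2\Bigl(\frac1{1+w_j}-\frac1{1+t}\Bigr)^+,
	\]
	which vanishes near the poles of $w_j$. This gives
	\[
		\int_{\{w_j<t\}}\eta^2|\nabla v_j|^2\le\int\zeta^2\,d\mu_j+2\int_{\{w_j<t\}}\eta|\nabla\eta||\nabla v_j|.
	\]
	We have $\int|\nabla\eta|^2\le\pi\Theta\sup|\nabla\zeta|^2$. Absorbing the last term and letting $t\to\infty$, we find a constant $\Lambda$ independent of $j$ with
	\begin{equation}\label{eq:log}
		\int_{X_j^{-1}\Omega}|\nabla v_j|^2\le\Lambda.
	\end{equation}

	\emph{Step 2: integrality.} Let $l_j(t)$ be the length of $\{w_j=t\}\cap X_j^{-1}\Omega$ in the metric induced by $X_j$. By the coarea formula and \eqref{eq:log},
	\[
		\int_0^\infty l_j(t)\,\frac{dt}{1+t}\le\sqrt{\pi\Theta\Lambda}.
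	\]
	Given $0<a<b<\infty$, we can thus choose regular values $t_j\in(a,b)$ of $w_j$, whose level sets avoid the branch points of $X$, such that
	\begin{equation}\label{eq:length}
		l_j(t_j)\le2\sqrt{\pi\Theta\Lambda}\Big/\log\frac{1+b}{1+a}.
	\end{equation}
	The restriction of $X_j$ to $\{w_j>t_j\}$ defines an integral varifold in $\Omega$. By minimality, its total first variation is at most $l_j(t_j)$. By \ref{V1}, a subsequence converges to an integral varifold $Z_{a,b}$. Its total first variation is bounded by the right side of \eqref{eq:length}, and
	\[
		\sigma^b\le\|Z_{a,b}\|\le\sigma^{a/2}.
	\]

	As $i\to\infty$, the weights of $Z_{i,i^2}$ tend to $\sigma^\infty$, and their first variations tend to zero. Another use of \ref{V1} proves \ref{S1}. Next, $\sigma^{1/i}$ increases to $\sigma$. So at a.e.\ point where $\theta>0$, some $Z_{1/(2i),1/i}$ has positive multiplicity. That multiplicity is an integer not exceeding $\theta$, which proves \ref{S2}.

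	\emph{Step 3: the limit equation.} Let $\overline\B(z,2r)\subset\Omega\setminus\spt\sigma^\infty$. For $t$ large, $\lambda(\overline\B(z,2r)\times[t,\infty])<\eps_0r^2$. Hence, for all large $j$,
	\[
		m_j\bigl(X_j^{-1}\B(z,2r)\cap\{w_j>t\}\bigr)\le\eps_0r^2.
	\]
	By \eqref{eq:log}, Lemma \ref{lem:exp} applies on the surface $X_j$ to the function $v_j-\log(1+t)$. It gives
	\begin{equation}\label{eq:L2}
		\limsup_{j\to\infty}\int_{X_j^{-1}\B(z,r)}w_j^2\,dm_j<\infty.
	\end{equation}
	By this uniform integrability, $(X_j)_*(w_jm_j)$ converges in $\Omega\setminus\spt\sigma^\infty$ to the first marginal of $t\,d\lambda(z,t)$. This marginal is absolutely continuous with respect to $\sigma$. It therefore equals $U\|V\|$, with $U=0$ a.e.\ on $\{\theta=0\}$.

	Let $\Pi(x)$ be the tangent plane of $X$ at $x$. Since $X_j$ is conformal and harmonic, \eqref{eq:PL} gives
	\[
		\int w_j\,\tr_{\Pi}D^2\phi(X_j)\,dm_j=\int\phi\,d(\mu_j-\nu_j).
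	\]
	By \eqref{eq:L2} and the Cauchy--Schwarz inequality, every weak limit of $(X_j,\Pi)_*(w_jm_j)$ over $\Omega\setminus\spt\sigma^\infty$ is absolutely continuous with respect to $V$. It is thus carried by the pairs $(z,T_zV)$, and its first marginal is $U\|V\|$. Passing to the limit proves \ref{S3}.
\end{proof}

\subsection{Dimension reduction}

\begin{lemma}\label{lem:tangent}
	Let $(V,\bar\mu,(\bar\nu_k))$ be a rescaled limit. For $\bar\mu$-a.e.\ $z$, there is a rescaled limit $(V',\mu',(c_k\mu'))$ in which $V'$ is a tangent cone to $V$ at $z$, $c_k=(d\bar\nu_k/d\bar\mu)(z)$, and $\mu'(\Omega)>0$.
\end{lemma}

\begin{proof}
	By the differentiation theorem for Radon measures \cite[Chapter 2]{Ma}, at $\bar\mu$-a.e.\ $z$ we have
	\[
		|\bar\nu_k-c_k\bar\mu|(\B(z,s))=o\bigl(\bar\mu(\B(z,s))\bigr)\quad\text{as }s\to0,
	\]
	and $\limsup_{s\to0}s^{-N}\bar\mu(\B(z,s))>0$. The latter yields radii $s_i\to0$ with $\bar\mu(\B(z,s_i))\le2^{N+1}\bar\mu(\B(z,s_i/2))$.

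	Apply the maps $y\mapsto(y-z)/s_i$, and divide $\bar\mu$ and $\bar\nu_k$ by $\bar\mu(\B(z,s_i))$. For each $i$ the result is a rescaled limit. A subsequence converges to a triple $(V',\mu',(c_k\mu'))$ with $\mu'(\overline\B(0,1/2))\ge2^{-N-1}$. By a diagonal argument, this triple is a rescaled limit as well.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
	By Lemma \ref{lem:tangent}, we may assume that $V$ is a cone, $\bar\mu(\Omega)>0$, and $\bar\nu_k=c_k\bar\mu$ with constants $c_k$. We must show that $\cK=\{k:c_k<1\}$ has at most $Q$ elements.

	If $\bar\mu(\Omega\setminus\{0\})>0$, we apply Lemma \ref{lem:tangent} again at a point of $\Omega\setminus\{0\}$. This keeps the $c_k$, and by \ref{V3} it replaces $V$ by a sum of half-planes with a common boundary line $\Gamma$. If now $\bar\mu(\Omega\setminus\Gamma)>0$, one more application replaces $V$ by a multiple of a plane. Three cases remain.

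	\emph{Case 1: in $\Omega$, the measure $\bar\mu$ is a point mass at the origin.} We claim that $0\in\spt\sigma_k^\infty$ for all $k\in\cK$. If not, choose $\zeta\in C_0^\infty(\Omega_k)$ equal to one near $0$, and put $\phi_\eps=-\zeta\log(|z|^2+\eps)$ for $0<\eps<1$. For every $2$-plane $P$,
	\[
		\tr_PD^2\log(|z|^2+\eps)\ge\frac4{|z|^2+\eps}-\frac{4|z|^2}{(|z|^2+\eps)^2}\ge0.
	\]
	Hence $\tr_PD^2\phi_\eps$ is bounded above independently of $\eps$. By Lemma \ref{lem:structure}\ref{S3}, so is $(1-c_k)\bar\mu(\{0\})\log(1/\eps)$, which is absurd.

	By \ref{V2} and Lemma \ref{lem:structure}\ref{S1}, each $\sigma_k^\infty$ with $k\in\cK$ has density at least one at $0$, and these densities have sum at most $\kappa\Theta$. As $\Theta\ge1$, we get $\#\cK\le\kappa\Theta\le Q$.

	\emph{Case 2: $V$ is a sum of half-planes bounded by $\Gamma$, and $\bar\mu(\Omega\setminus\Gamma)=0$.} Let $H_i$ be the distinct open half-disks in which the half-planes meet $\Omega\setminus\Gamma$, and let $p_i$ be their multiplicities. Then $\sum p_i\le2\Theta$, and the sum is even by \ref{V4}. So $\sum p_i\le2\lfloor\Theta\rfloor$.

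	We claim that for each $k\in\cK$ there is an $i$ with $\theta_k\ge1$ a.e.\ on $H_i$. If $\sigma_k^\infty\ne0$, then $\sigma_k^\infty(H_i)>0$ for some $i$, and the claim follows from the constancy statement in \ref{V2}. If $\sigma_k^\infty=0$, then $\Omega_k=\Omega$. By Lemma \ref{lem:structure}\ref{S3} and Weyl's lemma, $U_k$ is harmonic on each $H_i$. It does not vanish identically, because $(1-c_k)\bar\mu\ne0$ in $\Omega$. Being non-negative, it is positive throughout some $H_i$, and there $\theta_k\ge1$ a.e.

	By Lemma \ref{lem:structure}\ref{S2}, a given $H_i$ serves at most $\kappa p_i$ indices. Hence $\#\cK\le\kappa\sum p_i\le Q$.

	\emph{Case 3: $V$ is a plane $P$ with integer multiplicity $p\le\lfloor\Theta\rfloor$.} Let $a$ be the number of $k\in\cK$ with $\sigma_k^\infty\ne0$, and let $\cK'$ be the set of the other indices in $\cK$. By \ref{V2}, each of the first $a$ indices has $\theta_k\ge1$ a.e.\ on the disk $P\cap\Omega$. For $k\in\cK'$, the function $F_k=pU_k/(1-c_k)\ge0$ satisfies
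	\[
		\Delta F_k=\bar\mu\qquad\text{in }P\cap\Omega.
	\]
	By Lemma \ref{lem:structure}, $s=\kappa p-a$ is non-negative, and at a.e.\ point at most $s$ of the $F_k$ are positive.

	We now argue as in \cite{Er}. If $\#\cK'\ge2s+1$, then at a.e.\ point at least $s+1$ of the $F_k$ vanish. So some $s+1$ of them vanish on a common set of positive area. Their differences are harmonic, hence real analytic, and must vanish identically. Thus these $s+1$ functions agree a.e. They cannot all be positive on a set of positive area, so they are zero. This contradicts $\bar\mu(\Omega)>0$. Therefore $\#\cK\le a+2s\le2\kappa p\le Q$.
\end{proof}

\subsection{Completing the proof}

We now return from the limits to the surface itself and prove the following statement from the introduction.

\defectthm*

\begin{proof}
	Suppose first that $\mu(M)<\infty$. Both $n(r,D_k)/A(r)$ and $N(r,D_k)/T(r)$ then tend to $c_k=\nu_k(M)/\mu(M)\in[0,\infty]$. Discard the indices with $c_k\ge1$, and take $z_j=0$, $r_j\to\infty$, $L_j=1$. Along a subsequence $V_j$ converges, while $\bar\mu$ is a non-zero point mass at $0$ and $\bar\nu_k=c_k\bar\mu$. Case 1 above used only parts \ref{S1} and \ref{S3} of Lemma \ref{lem:structure}, which hold for $L_j=1$. It shows that at most $Q$ indices remain, as required.

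	From now on, let $\mu(M)=\infty$. It suffices to prove the estimates without positive parts, for a set $E$ independent of the hypersurfaces, since we can then apply them to every subfamily. We may also assume $q>Q$. Put $\nu=\sum_k\nu_k$.

	Fix a continuous function $\phi$ on $\R^N$ that is positive in $\B(0,1)$, vanishes elsewhere, and has integral one. We claim that for each $\eps>0$ there is $C_\eps$ such that
	\begin{equation}\label{eq:ball}
		\int\phi\Bigl(\frac{X-z}s\Bigr)\,d\bigl((q-Q)\mu-\nu\bigr)\le\eps\,\mu\bigl(X^{-1}\B(z,s)\bigr)+C_\eps
	\end{equation}
	for all $z\in\R^N$ and $s>0$. If not, choose $z_j$ and $r_j$ violating \eqref{eq:ball} with $C_\eps=j$, and put $L_j=\mu(X^{-1}\B(z_j,r_j))$. Then $L_j\to\infty$, $\mu_j(\B(0,1))=1$, and
	\[
		(q-Q)\int\phi\,d\mu_j-\sum_k\int\phi\,d\nu_{jk}>\eps.
	\]
	In particular, the $\nu_{jk}$ are locally uniformly bounded in $\B(0,1)$, and a subsequence produces a rescaled limit. The first integral converges, since $\phi$ vanishes on the unit sphere. The other integrals are lower semicontinuous. So $\int\phi\,d((q-Q)\bar\mu-\sum_k\bar\nu_k)\ge\eps$, contrary to Proposition \ref{prop:local}.

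	Let $0<\delta<1/2$ and $s=\delta r$. Integrate \eqref{eq:ball} against $s^{-N}dz$ over $\B(0,r-s)$. The resulting weight on $M$ lies between the characteristic functions of $\{|X|<r-2s\}$ and $\{|X|<r\}$. After renaming the constants, we obtain
	\begin{equation}\label{eq:global}
		(q-Q)A((1-2\delta)r)\le\sum_kn(r,D_k)+\eps A(r)+C_\eps\delta^{-N}.
	\end{equation}
	Integrating this against $dr/r$ with $\delta$ fixed gives, for $(1-2\delta)r\ge1$,
	\begin{equation}\label{eq:globalT}
		(q-Q)T((1-2\delta)r)\le\sum_kN(r,D_k)+\eps T(r)+C_\eps\delta^{-N}\log r.
	\end{equation}

	We finish with a growth lemma of Borel type. Let $F$ be continuous, non-decreasing and unbounded on $[2,\infty)$. For large integers $i$, choose $R_i$ with $F(R_i)=i^{2N+1}$, and set $\delta(r)=i^{-2}$ on $[R_i,R_{i+1})$. The set
	\[
		E_F=\bigcup_i\bigl[R_i,R_i/(1-2i^{-2})\bigr]
	\]
	has finite logarithmic measure. If $r\in[R_i,R_{i+1})\setminus E_F$, then $(1-2\delta(r))r\ge R_i$. Hence, as $r\to\infty$ outside $E_F$,
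	\[
		\delta(r)^{-N}=o(F(r)),\qquad F\bigl((1-2\delta(r))r\bigr)/F(r)\to1.
	\]

	The function $A$ is continuous, since the level sets of the non-constant real analytic function $|X|^2$ have zero area. We use $F=A$ in \eqref{eq:global}, and the non-decreasing function $F=T/\log r$ in \eqref{eq:globalT}. Let $E$ be the union of the two exceptional sets. Letting $r\to\infty$ outside $E$, and then $\eps\to0$, we find that the lower limits of $\sum_kn(r,D_k)/A(r)$ and $\sum_kN(r,D_k)/T(r)$ are at least $q-Q$. This completes the proof.
\end{proof}

\section{Examples}\label{sect:examples}

The first two examples show that the bounds are optimal in the sense stated in the introduction. The last two concern the hypotheses.

\begin{ex}\label{ex:towers}
	For every integer $\ell\ge2$, Karcher \cite{Ka} constructed a properly embedded, singly periodic minimal surface in $\R^3$, called a saddle tower, whose quotient by the period is conformally a sphere with $2\ell$ punctures. The case $\ell=2$ is Scherk's surface. The tower has one end and infinite genus. It is asymptotic to $2\ell$ half-planes, so $\Theta=\ell$. The projection to the quotient is a meromorphic function omitting exactly $2\ell$ values. Together with the exponential function on a plane, this shows that Theorem \ref{thm:sharp} is sharp for every value of $\lfloor\Theta\rfloor$.
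\end{ex}

\begin{ex}\label{ex:linear}
	By Iwaniec and Martin \cite{IM}, there is a non-injective map $F\colon\Sph^n\to\Sph^n$ whose iterates $F^j$ are all non-constant and $K_0$-quasiregular, with $K_0=K_0(n)$. Let $\ell=(\deg F)^j$, and choose a point $y$ with $\ell$ distinct pre-images under $F^j$. The manifold $M=\Sph^n\setminus(F^j)^{-1}\{y\}$ is an $\ell$-sheeted $K_0$-quasiregular cover of $\Sph^n\setminus\{y\}$, which is conformally $\R^n$. The inclusion $M\to\Sph^n$ is conformal and omits $\ell$ points. Thus the linear growth in Theorems \ref{thm:covers} and \ref{thm:general} cannot be improved.
\end{ex}

\begin{ex}
	Finite density cannot be dropped. Riemann's minimal examples are properly embedded in $\R^3$ with cubic area growth, and are conformally equivalent to a cylinder with infinitely many punctures. They therefore carry injective meromorphic functions omitting infinitely many values.
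\end{ex}

\begin{ex}
	The Poincar\'e inequality can fail even with one end and $\Theta=2$. Glue two copies of $\C$ crosswise along the slits $[4^j,4^j+1]$, $j\ge1$, and let $X=z$ be the projection to $\C$. Over the disk $|z-4^j|<4^{j-1}$, consider the function
	\[
		\pm\min\Bigl\{1,\frac{2\log^+(|z-4^j|/2)}{j\log2}\Bigr\},
	\]
	with opposite signs on the two sheets. Its Dirichlet integral is $O(1/j)$. On the ball of radius $2^j$ about the branch point $4^j$, its mean oscillation tends to one as $j\to\infty$. Hence no scale-invariant $2$-Poincar\'e inequality holds on this surface.
\end{ex}

\end{document}
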